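\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{lm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{re}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\title{\Large Smooth linearization of uniform lattices\\ near a fixed point in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Cairns and Ghys proved that analytic actions of higher rank lattices are linearizable near a fixed point, while $C^\infty$ actions need not be even $C^0$ linearizable. We give a condition on the linear part, stated in terms of stabilizers of closed orbits, under which every $C^\infty$ action of a uniform lattice is $C^\infty$ linearizable. The condition holds for representations of arbitrarily large dimension. It is automatic in dimension less than $n(n+1)/2$ for lattices in $SL(n,\R)$, $n\ge7$, and less than $2r^2-r-1$ for lattices in $Sp(2r,\R)$, $r\ge4$. Counterexamples in dimensions $n^2-1$ and $2r^2+r$ show that the first bound is sharp up to a factor $2$ and that the second is asymptotically sharp.
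\end{abstract}

\section{Introduction}

Let $V=\R^m$ and let $\rho$ be a homomorphism from a group $\Gamma$ to the group of germs of $C^\infty$ diffeomorphisms of $V$ fixing the origin $O$. We call $\rho$ a \emph{smooth local action}, and the representation $\gamma\mapsto D\rho(\gamma)(O)$ its \emph{linear part}. The action is \emph{$C^k$ linearizable} if one germ $H$ of a $C^k$ diffeomorphism fixing $O$ satisfies
\begin{equation}\label{conj}
\rho(\gamma)\circ H=H\circ D\rho(\gamma)(O),\qquad\forall\gamma\in\Gamma .
\end{equation}
For $\Gamma=\mathbb Z$ and a hyperbolic linear part, Sternberg \cite{St} showed that a formal solution of (\ref{conj}) yields a smooth one. Dumortier and Roussarie \cite{DR} and Chaperon \cite{Ch} extended this to abelian groups of higher rank. For semisimple Lie algebras, analytic actions are linearizable \cite{GS,Ku}, but smooth ones may fail to be \cite{GS}.

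Cairns and Ghys \cite{CG} studied the problem for $SL(n,\R)$ and for lattices (see also \cite{Fi}). They proved the following:
\begin{description}
\item[{\rm(i)}] smooth actions of $SL(n,\R)$ on $(\R^n,O)$ are smoothly linearizable;
\item[{\rm(ii)}] analytic local actions of higher rank lattices are analytically linearizable, in every dimension;
\item[{\rm(iii)}] a smooth action of $SL(3,\mathbb Z)$ on $(\R^8,O)$ is not $C^0$ linearizable.
\end{description}
Local linearization is a basic tool in classifying actions on closed manifolds. For example, (i) is used in \cite{FMe}. Recent work such as \cite{RHW,So} treats analytic actions. For smooth actions of higher rank lattices with unbounded linear part, we know of no published positive result. This leaves the question: \emph{For which linear parts, and up to which dimension, is every smooth local action of a lattice smoothly linearizable?}

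In this paper we address the question for uniform lattices. We follow the strategy by which W.~M.~Zhang and W.~N.~Zhang \cite{ZZ} linearized planar saddles. They solve functional equations for the jet of the conjugacy along the invariant manifolds and extend that jet by Whitney's theorem. In the resulting flattened coordinates, rescaled iterates of the map converge. A lattice has no distinguished invariant manifolds and no distinguished sequence of iterates. We replace the former by a cone $Z$ of minimal vectors, and choose the latter by a convex minimization that depends on the point.

In Section 2 we prove, for any representation of any semisimple matrix group, that flatness along $Z$ implies smooth linearizability. In Section 3 we linearize every action for which the stabilizers of the nonzero points of $Z$ are large, in a sense defined there. This covers all actions of uniform lattices in $SL(n,\R)$, $n\ge7$, with $m<n(n+1)/2$, and in $Sp(2r,\R)$, $r\ge4$, with $m<2r^2-r-1$. The flattening lemma needed for this is proved in Section 4. Section 5 gives counterexamples showing that the critical dimension is quadratic in the rank, and lists the cases that remain open.

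Throughout, $G$ is a connected noncompact semisimple matrix group stable under transposition, $\g=\kk\oplus\p$ is its Cartan decomposition, $K=\exp\kk$, and $\|g\|$ is the Hilbert--Schmidt norm. The group $\Gamma$ is a uniform lattice in $G$, $\Omega:=G/\Gamma$, and $o\in\Omega$ is the identity coset. The space $V$ is a $G$-module with a $K$-invariant inner product for which $\p$ acts symmetrically. A map is \emph{flat} along a set if it vanishes there with all its derivatives. The letters $C,c$ denote positive constants that may change. We use two facts from \cite{BCR}: a semialgebraic function of $T\ge1$ grows at most like a power of $T$, and it is $O(T^{-c})$ if it tends to $0$.

\section{Convergence of rescaled iterates}

In this section we assume that
\begin{equation}\label{formal}
\rho(\gamma)-\gamma\ \text{ is flat at }O,\qquad\forall\gamma\in\Gamma .
\end{equation}
For $z\in V$ put $\p_z:=\{Y\in\p:Yz=0\}$, and define
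\[
\M:=\{z\in V:\langle Yz,z\rangle=0\ \ \forall Y\in\p\},\qquad Z:=\{z\in\M:\p_z\ne0\}.
\]
Both are closed, $K$-invariant, semialgebraic cones. By \cite{KN,RS}, an orbit of $G$ is closed if and only if it meets $\M$, and $G_z=(K\cap G_z)\exp\p_z$ for $z\in\M$. Thus $z\in\M$ belongs to $Z$ exactly when $G_z$ is noncompact.

We first suspend the action. Choose a left $K$-invariant $\chi\in C_c^\infty(G)$ with $\sum_\gamma\chi(g\gamma^{-1})=1$, and put
\[
\Psi_g:=\sum_{\gamma\in\Gamma}\chi(g\gamma^{-1})\,g\gamma^{-1}\rho(\gamma).
\]
Then $\Psi_g-g$ is flat at $O$, $\Psi_{g\gamma}=\Psi_g\rho(\gamma)$, and $\Psi_{kg}=k\Psi_g$ for $k\in K$. Hence $\beta(g,g'o):=\Psi_{gg'}\Psi_{g'}^{-1}$ defines a germ along $G\times\Omega\times\{O\}$ of a smooth map $(g,\omega,x)\mapsto\beta(g,\omega)x$ such that
\begin{description}
\item[{\rm(B1)}] $\beta(gg',\omega)=\beta(g,g'\omega)\beta(g',\omega)$;
\item[{\rm(B2)}] $\beta(g,\omega)-g$ is flat at $O$, and $\beta(k,\omega)=k$ for $k\in K$;
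\item[{\rm(B3)}] $\gamma\mapsto\beta(\gamma,o)$ is smoothly conjugate to $\rho$.
\end{description}
We call any such $\beta$ a \emph{cocycle of $\rho$}. Identity (B1) is one of germs, so it holds on a fixed ball when $g,g'$ lie in a compact set. Suppose that $U_\omega(x)$ is smooth, that $U_\omega-\id$ is flat at $O$, and that $U_{k\omega}k=kU_\omega$ for $k\in K$. Then $U_{g\omega}^{-1}\beta(g,\omega)U_\omega$ is again a cocycle of $\rho$.

For $Y\in\g$, let $\widehat Y$ and $\widetilde Y$ be the vector fields generating $(\omega,x)\mapsto(g\omega,gx)$ and $(\omega,x)\mapsto(g\omega,\beta(g,\omega)x)$ along $g=e^{tY}$. They are defined on $\Omega\times B$ for a ball $B$ around $O$. The difference $\theta_Y:=\widetilde Y-\widehat Y$ takes values in $V$ and is zero for $Y\in\kk$. We say that $\beta$ is \emph{flat along} $A\subset V$ if, for some $B$, all $\theta_Y$ are flat along $\Omega\times(A\cap B)$.

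Next we choose the iterates. For $|v|=1$ and $0<s\le1$ consider the proper, left $K$-invariant function
\[
f(g):=(1-s)|gv|^2+s\|g\|^2 .
\]
For $0\ne Y\in\p$, the second derivative of $f(e^{tY}g)$ at $t=0$ is
\begin{equation}\label{hess}
4(1-s)|Ygv|^2+4s\|Yg\|^2>0 .
\end{equation}
So $f$ has a unique minimizer $q=q(v,s)$ in $\exp\p$. It is smooth and semialgebraic in $(v,s)$, and is characterized by
\begin{equation}\label{crit}
(1-s)\langle Yqv,qv\rangle+s\langle Yq,q\rangle=0,\qquad\forall Y\in\p .
\end{equation}
Since $\|g\|\ge\|1\|$, we have $q(v,1)=1$ and $|qv|\le1$. Comparing the minima for two values of $s$ shows that $\|q\|$ is nonincreasing in $s$. Let $\eta(v,s)$ be the minimum of (\ref{hess}) over unit $Y$ at $g=q$, and put
\[
R(v,s):=\max_{s\le s'\le1}\big(\|q(v,s')\|+\eta(v,s')^{-1}\big)\ge1 .
\]

\begin{lm}\label{path}
We have $\dist(qv,Z)\le CR^{-c}$. Moreover, $q^{\pm1}$ and each of their derivatives in $(v,s)$ are bounded by a constant times a power of $R$.
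\end{lm}

{\bf Proof}. All the quantities are semialgebraic. Where $R\le T$, the point $q$ stays in a compact set and (\ref{crit}) is uniformly nondegenerate, so each derivative is bounded. This gives the second assertion. For the first, it suffices to show that if $R(v_j,s_j)\to\infty$ and $z_j:=q_jv_j\to z$, then $z\in Z$. We pass to subsequences freely.

Suppose that $q_j=e^{T_jY_j}$ with $Y_j\to Y$ unit vectors and $T_j\to\infty$. Put $\varphi(t):=|e^{tY_j}v_j|^2$ and $\psi(t):=\|e^{tY_j}\|^2$. Since $\psi$ is log-convex, $\psi'(T_j)\ge c\psi(T_j)$. By (\ref{crit}),
\[
-(1-s_j)\varphi'(T_j)=s_j\psi'(T_j)>0 .
\]
As $\varphi$ is convex and positive with $\varphi(0)=1$, it decreases on $[0,T_j]$ and $|\varphi'(T_j)|\le1/T_j$. Hence $s_j\|q_j\|^2\to0$, and (\ref{crit}) gives $z\in\M$. The convex function $t\mapsto|e^{-tY}z|^2$ is at most $1$ for $t\ge0$ and has zero derivative at $0$. It is therefore constant for $t\ge0$, so $Yz=0$.

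Suppose instead that $q_j$ is bounded. Then there are $s_j'\ge s_j$ with $\eta(v_j,s_j')\to0$, and $q_j':=q(v_j,s_j')$ is bounded. By (\ref{hess}), $s_j'\to0$ and $z':=\lim q_j'v_j$ is killed by a unit vector of $\p$. By (\ref{crit}), $z\in\M$. Since $z\in Gz'$, the group $G_z$ is noncompact. \qquad$\Box$

\begin{thm}\label{T1}
Assume {\rm(\ref{formal})}. If $\rho$ has a cocycle that is flat along $Z$, then $\rho$ is $C^\infty$ linearizable. In particular, this is the case if $Z=\{O\}$.
\end{thm}

{\bf Proof}. Pull back the span of the fields $\widetilde Y$ by $(g,y)\mapsto(go,gy)$. On $\{(g,y):gy\in B\}$ we get the integrable system
\begin{equation}\label{pf}
dy=\Theta(dg)(y),\qquad\Theta(Yg)(y):=g^{-1}\theta_Y(go,gy).
\end{equation}
Its solution through $(1,y_0)$ is $g\mapsto g^{-1}\beta(g,o)y_0$. The system is invariant under $(g,y)\mapsto(g\gamma^{-1},\gamma y)$ for $\gamma\in\Gamma$.

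Let $\mathcal B\subset G$ be a connected, relatively compact open set containing $1$ and a finite generating set of $\Gamma$. For $b\in\mathcal B$ and small $x\ne O$ put
\[
g(b,x,s):=q(bx/|bx|,s)\,b,\qquad R:=R(bx/|bx|,s),\qquad\Xi(s,b,x,y):=\Theta(\partial_sg)(y).
\]
Fix $p$ such that $|gy|\le CR^p|y|$ for all $y$. In the tube $|y-x|\le|x|R^{-p-1}$, Lemma \ref{path} gives $|gy|\le C|x|$ and $\dist(gy,Z)\le C|x|R^{-c}$. Each derivative of $g^{\pm1}$ costs only powers of $R$ and $|x|^{-1}$, while $\theta$ is flat along $Z$. Therefore, in the tube,
\begin{equation}\label{xi}
|\partial^\alpha\Xi|\le C_{\alpha,N}(|x|/R)^N,\qquad\forall\alpha,N,
\end{equation}
where the derivatives are taken in $(b,x,y)$.

For $0<\varepsilon<1$ solve $\partial_sy=\Xi$ on $[\varepsilon,1]$ with $y(\varepsilon)=x$. Since $R$ is nonincreasing in $s$, we have $|y(s)-x|\le C(|x|/R)^{p+2}$ as long as the solution is in the tube. So it never leaves the tube if $|x|$ is small, independently of $\varepsilon$. Put $H_\varepsilon(b,x):=y(1)$. For $b=1$ this is the rescaled iterate $\beta(g,o)^{-1}gx$ at $g=g(1,x,\varepsilon)$, continued along the path. By (\ref{xi}), the variational equations and Gronwall's inequality,
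\[
|\partial^\alpha(H_\varepsilon-x)|\le C_{\alpha,N}|x|^N,\qquad|H_\varepsilon-H_{\varepsilon'}|\le C|\varepsilon-\varepsilon'| .
\]
Hence $H_\varepsilon$ converges with all derivatives, locally uniformly in $x\ne O$, to a map $H(b,x)$. Moreover, $H(b,x)-x$ extends smoothly to $O$ and is flat there.

We claim that $b\mapsto H(b,x)$ solves (\ref{pf}). By integrability, the defect $e:=\partial_by-\Theta(\partial_bg)(y)$ satisfies $\partial_se=(\partial_y\Xi)e$. Thus $|e(1)|\le C|e(\varepsilon)|$, and it suffices to show that $e(\varepsilon)=-\Theta(\partial_bg)(x)$ tends to $0$ with $\varepsilon$. If $R\to\infty$, this follows as in (\ref{xi}). Otherwise $R$ is bounded. The coset $Kg$ is then a uniformly nondegenerate critical point of
\[
|gx|^2+\frac{\varepsilon}{1-\varepsilon}|bx|^2\|gb^{-1}\|^2
\]
lying in a compact set, so its derivative in $b$ is $O(\varepsilon)$. Since $\theta_Y=0$ for $Y\in\kk$, the claim follows.

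Consequently $H(\gamma,x)=\gamma^{-1}\beta(\gamma,o)H(1,x)$ for each generator $\gamma$. On the other hand, $g(1,\gamma x,s)=g(\gamma,x,s)\gamma^{-1}$, so the invariance of (\ref{pf}) gives $H(1,\gamma x)=\gamma H(\gamma,x)$. Hence $H(1,\gamma x)=\beta(\gamma,o)H(1,x)$, and (B3) completes the proof. \qquad$\Box$

\begin{re}{\rm
For a diagonalizable linear flow, the analogue of $Z$ is the center subspace. The condition $Z=\{O\}$ is a nonabelian form of Chaperon's weak hyperbolicity \cite{Ch}. It holds for $SL(n,\R)$ acting on any number of copies of $\R^n$. A retraction onto minimal vectors was used for flat Poisson cohomology of $\mathfrak{sl}_2(\mathbb C)$ by M\u{a}rcu\c{t} and Zeiser \cite{MZ}.}
\end{re}

\section{Linearization of higher rank lattices}

In this section and the next, $G=G_1\times G_c$, where $G_1$ is simple of real rank at least $2$ and $G_c$ is compact, possibly trivial. The group $\Gamma$ is a uniform lattice of $G_1$, embedded in $G$ by means of a homomorphism to $G_c$ with dense image. We use the following theorem of Fisher and Hitchman \cite{FH}, which extends vanishing theorems of Raghunathan.
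\begin{description}
\item[{\rm(FH)}] If $\Lambda$ is a uniform lattice in a simple matrix group of real rank at least $2$, then $H^1(\Lambda,\pi\otimes W)=0$ for every unitary $\Lambda$-module $\pi$ and every finite-dimensional $\Lambda$-module $W$.
\end{description}

For $z\in Z$ let $L_z\subset G_1$ be the connected group with Lie algebra $\p_z+[\p_z,\p_z]$. It is normal and cocompact in $G_z$. We call such a group $L$, with Lie algebra $\lf$, \emph{large} if it is simple of real rank at least $2$ and there are $Y_0\in\lf\cap\p$ and $\kappa>\|\ad_\g Y_0\|$ such that
\begin{equation}\label{decay}
|\langle\pi(e^{tY_0})u,u'\rangle|\le C_d\,e^{-\kappa t}\|u\|\,\|u'\|,\qquad\forall t\ge0 .
\end{equation}
Here $\pi$ is any unitary representation of $L$ without invariant vectors, and $u,u'$ are any vectors whose $(K\cap L)$-orbits span spaces of dimension at most $d$.

The following lemma will be proved in Section 4.

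\begin{lm}\label{flatten}
Assume {\rm(\ref{formal})}. If $L_z$ is large for every $z\in Z\setminus\{O\}$, then $\rho$ has a cocycle that is flat along $Z$.
\end{lm}

\begin{thm}\label{T2}
Suppose that $L_z$ is large for every $z\in Z\setminus\{O\}$. Then every smooth local action of $\Gamma$ whose linear part is the $G$-module $V$ is $C^\infty$ linearizable.
\end{thm}

{\bf Proof}. If the Taylor series of $\rho$ is linear below degree $p\ge2$, its terms of degree $p$ form a cocycle with values in a finite-dimensional module. By (FH), a polynomial change of coordinates removes them. Induction and Borel's lemma give (\ref{formal}), as in \cite{CG}. Now apply Lemma \ref{flatten} and Theorem \ref{T1}. \qquad$\Box$

\begin{thm}\label{T3}
Every smooth local action on $\R^m$ of a uniform lattice in $G_1$ is $C^\infty$ linearizable in each of the following cases:
\begin{description}
\item[{\rm(i)}] $G_1=SL(n,\R)$, $n\ge7$ and $m<n(n+1)/2$;
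\item[{\rm(ii)}] $G_1=Sp(2r,\R)$, $r\ge4$ and $m<2r^2-r-1$.
\end{description}
\end{thm}

{\bf Proof}. We may pass to a subgroup $\Gamma'$ of finite index. Indeed, if $H$ linearizes $\Gamma'$ and $DH(O)=\id$, then the average of $D\rho(\gamma)(O)^{-1}H^{-1}\rho(\gamma)$ over $\Gamma'\backslash\Gamma$ linearizes $\Gamma$. By Margulis superrigidity (\cite{Ma}; see \cite[\S16.4]{Mo}), on a subgroup of finite index the linear part is the product of a representation of $G_1$ and a commuting representation with compact closure $G_c$. We may take $G_c$ connected, and it is semisimple because $\Gamma$ has finite abelianization. It remains to check the hypothesis of Theorem \ref{T2}, which involves only the action of $G_1$.

Oh \cite[Theorem 1.1]{Oh} proved the following for a split simple matrix group of rank at least $2$. If $Y_0$ lies in the closed positive chamber and $\mathcal O$ is a strongly orthogonal set of positive roots, then (\ref{decay}) holds for every $\kappa<\frac12\sum_{\alpha\in\mathcal O}\alpha(Y_0)$. Take $Y_0$ with as many pairs of eigenvalues $\pm1$ as possible, and any remaining eigenvalue $0$. For $SL(l,\R)$ the roots $e_i-e_{l+1-i}$ allow any $\kappa<[l/2]$. For $Sp(2l,\R)$ the roots $2e_i$ allow any $\kappa<l$. In the standard embeddings into $G_1$ we have $\|\ad_\g Y_0\|\le2$. Hence $SL(l,\R)$ is large for $l\ge6$, and $Sp(2l,\R)$ is large for $l\ge3$.

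In case (i), Weyl's dimension formula leaves two possibilities for $V$, up to duality and trivial summands. The first is $(\R^n)^a\oplus(\R^{n*})^b$ with $a+b\le n/2$. Write $z=(P,Q)$ with matrices of sizes $n\times a$ and $n\times b$. Then $z\in\M$ means that $PP^T-QQ^T$ is scalar, hence zero because its rank is less than $n$. So $P$ and $Q$ have the same column space, of dimension $j\le n/4$. Thus $L_z\cong SL(n-j,\R)$ with $n-j\ge6$. The second possibility is $\Lambda^2\R^n$. Here $z\in\M$ means that $zz^T$ is scalar. Then either $z=0$ and $L_z=G_1$, or $n$ is even and $L_z\cong Sp(n,\R)$. All these groups are large.

In case (ii), $V$ is $(\R^{2r})^a$ with $a\le r-1$, up to trivial summands. A matrix $P$ lies in $\M$ exactly when $PP^T$ commutes with the standard complex structure. Its column space is then complex, of real dimension $2j\le r-1$. So $L_z\cong Sp(2r-2j,\R)$ with $r-j\ge3$, which is large. \qquad$\Box$

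\begin{re}{\rm
Theorem \ref{T2} has no restriction on dimension. For $SL(n,\R)$ it applies to $(\R^n)^a\oplus(\R^{n*})^b\oplus\R^c$ whenever $\min\{a,b\}\le n-6$. Indeed, if $PP^T-QQ^T$ is a nonzero scalar, then $P$ or $Q$ has rank $n$ and $\p_z=0$.}
\end{re}

\begin{re}{\rm
The local rigidity theorem of Fisher and Margulis \cite{FM} concerns actions on compact manifolds. It does not apply directly here, because cutting off a local action destroys the group relations. For the same reason, the bump functions used for a single map in \cite{ZZ} are not available.}
\end{re}

\section{Flattening of the action along $Z$}

We prove Lemma \ref{flatten} in three stages. We first solve linear functional equations over a large group $L$. We then flatten the action of $L$ along its fixed space. Finally we pass from $L$ to $G$.

Fix a large group $L$ and a uniform lattice $\Lambda\subset L$, which exists by \cite{Bo}. Take a finite symmetric generating set $S$ of $\Lambda$ and finitely many defining relations $\lambda_1\cdots\lambda_p=1$ with $\lambda_i\in S$, including the relations $\lambda\lambda^{-1}=1$. If $\Lambda$ acts on a Hilbert space $E$ by bounded operators, define
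\[
d_0f:=(\lambda f-f)_{\lambda\in S},\qquad
d_1a:=\Big(\sum_{i}\lambda_1\cdots\lambda_{i-1}a_{\lambda_i}\Big)_{\rm relations}
\]
for $f\in E$ and $a\in E^S$. Consider the estimates
\[
{\rm(E1)}\quad\|f\|\le C\|d_0f\|,\qquad\qquad{\rm(E2)}\quad\dist(a,d_0E)\le C\|d_1a\| .
\]
Let $\mathcal H^k$ be the Sobolev space of order $k$ on $\Omega$, and $\mathcal H_0^k$ its subspace of mean zero. The derivative $\nabla f(\omega)(Y):=\partial_tf(e^{tY}\omega)|_{t=0}$ is a $G$-map $\mathcal H_0^{k+1}\to\mathcal H_0^k\otimes\g^*$ and is bounded below. Differentiation thus trades smoothness for a finite-dimensional twist, which is the motivation for (FH) in \cite{FH}.

\begin{lm}\label{coh}
For every finite-dimensional $L$-module $W$, the module $\mathcal H_0^k\otimes W$ satisfies {\rm(E1)} for $k\ge-1$ and {\rm(E2)} for $k\ge0$.
\end{lm}

{\bf Proof}. By means of $\nabla^{k+1}$, it suffices to prove (E1) for $k=-1$. We may assume $W$ irreducible. Let $L$ act diagonally on $E:=L^2(L/\Lambda,\mathcal H_0^{-1})$ and on $\pi:=L^2(L/\Lambda,\mathcal H_0^0)$. Since $\Gamma$ is dense in $G_c$, the Howe--Moore theorem shows that $\pi$ has no invariant vectors.

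Take $f\in\mathcal H_0^{-1}\otimes W$ and put $\delta:=\|d_0f\|$. With a bounded measurable section $\varsigma:L/\Lambda\to L$, define $F\in E\otimes W$ by $F(\xi):=\varsigma(\xi)f$. Then $\|f\|\le C\|F\|$, and $\|lF-F\|\le C\delta$ for $l$ in any fixed compact subset of $L$. Averaging over $K\cap L$ changes $F$ by at most $C\delta$. We may therefore regard $F$ as a $(K\cap L)$-equivariant map $W^*\to E$.

Let $w\in W^*$ be an eigenvector of $Y_0$ with eigenvalue $\mu\ge0$, and put $e:=F(w)$. Let $(Y_i)$ be an orthonormal basis of $\g$ for a $K$-invariant inner product, acting on the $\Omega$-variable. Put $u:=(1-\sum Y_i^2)^{-1}e$, and normalize the norm by $\|e\|^2=\langle e,u\rangle=\|u\|^2+\sum\|Y_iu\|^2$. For $a:=e^{tY_0}$ we have
\[
\langle ae,u\rangle=\langle au,u\rangle+\sum_i\langle aY_iu,(\Ad a\,Y_i)u\rangle .
\]
The vectors $u$ and $Y_iu$ belong to $\pi$, and their $(K\cap L)$-orbits span spaces of dimension at most $\dim\g\cdot\dim W$. By (\ref{decay}) and $\kappa>\|\ad_\g Y_0\|$, we can fix $t$, independently of $f$, so that $|\langle ae,u\rangle|\le\frac12\|e\|^2$. Since $\|ae-e^{\mu t}e\|\le C\delta$, we get $\|e\|\le C\delta$. Finitely many translates of $w$ span $W^*$, so $\|F\|\le C\delta$. This proves (E1).

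Suppose that (E2) fails for $k=0$. Then there are bounded $a_j$ with $d_1a_j\to0$ and $\dist(a_j,\operatorname{im}d_0)=1$. They define a cocycle in the ultrapower of $\mathcal H_0^0$ tensored with $W$, and this cocycle is not a coboundary. That contradicts (FH).

Assume (E2) at level $k$ for all $W$. Put $E:=\mathcal H_0^k\otimes\g^*\otimes W$, and identify $\mathcal H_0^{k+1}\otimes W$ with its closed image $E'\subset E$ under $\nabla$. We have $H^1(\Omega,\R)=0$, because $\pi_1(\Omega)$ is a lattice in the universal cover of $G$, which has property (T) \cite{BHV}. By Hodge theory, the exterior derivative then embeds $E/E'$ as a closed submodule of $\mathcal H_0^{k-1}\otimes\Lambda^2\g^*\otimes W$. So $E/E'$ satisfies (E1).

Given $a\in(E')^S$, choose $f\in E$ with $\|a-d_0f\|\le C\|d_1a\|$. This is possible since $d_0E$ is closed. Applying (E1) in $E/E'$ gives $\dist(f,E')\le C\|d_1a\|$. Replacing $f$ by the nearest point of $E'$ proves (E2) at level $k+1$. \qquad$\Box$

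\medskip
The constants form a complement $W$ to $\mathcal H_0^k\otimes W$, and $H^1(\Lambda,W)=0$. Also $W^\Lambda=W^L$ by Borel density. We obtain, for all $k\ge0$:
\begin{description}
\item[{\rm(C1)}] on $\mathcal H^k\otimes W$, the operator $d_0$ has kernel $W^L$ and closed range, and (E2) holds;
\item[{\rm(C2)}] $d_0$ has a linear right inverse $\mathcal P$ on $\ker d_1$, which is independent of $k$ and bounded in each $\mathcal H^k$.
\end{description}

Let $V_0$ be the fixed space of $L$ and let $V':=V_0^\perp$. We write points of $V$ as $x_0+y$ accordingly. Let $K'$ be the normalizer of $L$ in $K$.

\begin{lm}\label{sub}
Suppose that $\beta$ is flat along a closed $K'$-invariant set $A\subset V_0$ containing $O$. Then there is a smooth $U_\omega(x)$, defined near $\Omega\times\{O\}$, such that
\begin{description}
\item[{\rm(i)}] $U-\id$ is flat along $\Omega\times A$, and $U_{k\omega}k=kU_\omega$ for $k\in K'$;
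\item[{\rm(ii)}] $\beta(l,\omega)U_\omega-U_{l\omega}\,l$ is flat along $\Omega\times V_0$ for $l\in L$ near $1$.
\end{description}
\end{lm}

{\bf Proof}. For $Y\in\lf$ the field $\widehat Y$ preserves $\Omega\times A$. Hence $\beta(\lambda,\omega)-\lambda$ is flat along $\Omega\times A$ for $\lambda\in S$.

\emph{Step 1: the 1-jet.} For small $x_0\in V_0$ we seek $\sigma:\Omega\to V$ and $J:\Omega\to GL(V)$ such that, for $\lambda\in S$,
\begin{equation}\label{fe}
\sigma(\lambda\omega)=\beta(\lambda,\omega)\sigma(\omega),\qquad
J(\lambda\omega)\lambda=B_\lambda(\omega)J(\omega),
\end{equation}
where $B_\lambda(\omega)$ is the derivative of $\beta(\lambda,\omega)$ at $\sigma(\omega)$. We use Stowe's stability argument \cite{Sto} in a Hilbert space. Fix $k>\dim\Omega/2$ and put
\[
w:=(\sigma-x_0,J-\id)\in\mathcal H^k\otimes(V\oplus\operatorname{End}V).
\]
Equations (\ref{fe}) have the form $F_\lambda(x_0,w)=w$. The maps $F_\lambda$ are smooth near $(O,0)$, because $\beta$ enters only by composition on the left. They satisfy the relations of $\Lambda$. Moreover, $F_\lambda(O,0)=0$ and $\partial_wF_\lambda(O,0)=\lambda$.

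Put $\delta(x_0,w):=(F_\lambda(x_0,w)-w)_{\lambda\in S}$. By (C1) and the implicit function theorem, there is a smooth $w(x_0)\perp\ker d_0$ with $w(O)=0$ and $\delta:=\delta(x_0,w(x_0))\perp\operatorname{im}d_0$. Each relation gives, with $x_0$ suppressed,
\[
0=\sum_i\big\{F_{\lambda_1}\cdots F_{\lambda_{i-1}}(w+\delta_{\lambda_i})-F_{\lambda_1}\cdots F_{\lambda_{i-1}}(w)\big\}.
\]
Thus $\|d_1\delta\|\le o(1)\|\delta\|$ as $x_0\to O$. But $\|\delta\|\le C\|d_1\delta\|$ by (E2), so $\delta=0$ for small $x_0$. Since $\|w(x_0)\|\le C\|\delta(x_0,0)\|$, the map $w$ is flat along $A$.

\emph{Step 2: smoothness.} Suppose that $x_0\mapsto w\in\mathcal H^k$ is smooth. Differentiating (\ref{fe}) in $\omega$, we find that $\xi:=J^{-1}\nabla\sigma$ and $\zeta:=J^{-1}\nabla J$ satisfy
\begin{align*}
\xi(\lambda\omega)\circ\Ad\lambda-\lambda\xi(\omega)&=J(\lambda\omega)^{-1}(\nabla\beta)(\lambda,\omega)(\sigma(\omega)),\\
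\zeta(\lambda\omega)\circ\Ad\lambda-\lambda\zeta(\omega)\lambda^{-1}&=J(\lambda\omega)^{-1}\nabla B_\lambda(\omega)J(\omega)\lambda^{-1}.
\end{align*}
The first line shows that $d_0\xi$ is a smooth function of $x_0$ with values in $\mathcal H^k$. By (C1), $\xi-\mathcal Pd_0\xi$ is constant in $\omega$. So $\xi$ is smooth into $\mathcal H^k$, and $\sigma$ is smooth into $\mathcal H^{k+1}$. The second line then gives the same conclusion for $J$. By induction, $\sigma$ and $J$ are smooth in $(\omega,x_0)$, for $x_0$ in a fixed ball.

\emph{Step 3: higher jets.} After conjugation by $x_0+y\mapsto\sigma+Jy$ we have, with $p=2$,
\[
\beta(\lambda,\omega)(x_0+y)=x_0+\lambda y+a_\lambda(\lambda\omega,x_0)(\lambda y)+O(|y|^{p+1}),
\]
where $a_\lambda$ is a homogeneous polynomial of degree $p$ on $V'$. For any $p\ge2$ the relations give $d_1a=0$, since $2p-1>p$. Conjugation by $\id-\mathcal Pa$ raises $p$ by one. Each $\mathcal Pa$ is smooth on the same ball of $V_0$ and is flat along $A$. Borel's lemma gives a smooth $U$, with $U-\id$ flat along $\Omega\times A$, such that (ii) holds for $l\in S$.

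\emph{Step 4: from $\Lambda$ to $L$.} Work in the coordinates $U$, and write $\equiv$ for equality to infinite order along $\Omega\times V_0$. Each $\lambda\in S$ now acts linearly to infinite order, and it carries $\theta_Y$ to $\theta_{\Ad\lambda Y}$ to infinite order. By (C1), every Taylor coefficient in $y$ of $(\theta_Y)_{Y\in\lf}$ is constant in $\omega$ and $L$-invariant. So $[\widehat Y,\theta_{Y'}]\equiv-\theta_{[Y,Y']}$ for $Y,Y'\in\lf$. Both $\widehat Y$ and $\widetilde Y$ reverse brackets, and therefore
\[
\theta_{[Y,Y']}\equiv[\theta_Y,\theta_{Y'}].
\]
Let $|\theta|$ be the maximum of $|\theta_Y|$ over a basis of $\lf$. Since $\lf=[\lf,\lf]$ and $\partial_x\theta$ is small near $O$, we get $|\theta|\le\frac12|\theta|+O(|y|^N)$ for every $N$. Thus $\theta_Y\equiv0$ for $Y\in\lf$, which is (ii).

\emph{Step 5: $K'$-equivariance.} In the original coordinates put $\mathcal V:=U(\Omega\times V_0)$. It is a union of graphs of small $L$-invariant sections. Conversely, consider any small continuous $L$-invariant section. In the coordinates $U$, its $V'$-component $y$ satisfies $\|d_0y\|_{L^2}\le C\|y\|_\infty\|y\|_{L^2}$. Since $V'$ has no fixed vectors, (C1) forces $y=0$. Hence the germ of $\mathcal V$ is $K'$-invariant.

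The map $h(\omega,x):=U_\omega^{-1}(x)$ sends $\mathcal V$ into $V_0$, and $\widetilde Yh-Yh$ is flat along $\mathcal V$ for $Y\in\lf$. These conditions are linear in $h$, and they also hold for $k^{-1}h(k\omega,kx)$ with $k\in K'$. We average over $K'$ and invert in $x$ to obtain the required $U$. \qquad$\Box$

\medskip
{\bf Proof of Lemma \ref{flatten}}. There are finitely many conjugacy classes of semisimple subalgebras in $\g$ \cite{Ri}. If two subalgebras stable under transposition are conjugate by $ke^Y$, with $k\in K$ and $Y\in\p$, then $e^{2Y}$ normalizes the first. Hence so does $Y$, and the two are conjugate by $k$. So the groups $L_z$, $z\in Z\setminus\{O\}$, fall into finitely many $K$-conjugacy classes. List representatives $L_1,L_2,\dots$ by nonincreasing dimension, and put
\[
A_0:=\{O\},\qquad A_i:=A_{i-1}\cup K(\M\cap V^{L_i}),
\]
where $V^{L_i}$ is the fixed space of $L_i$. These are closed semialgebraic cones, and the last one is $Z$. Assuming that $\beta$ is flat along $A:=A_{i-1}$, we make it flat along $A_i$. Put $L:=L_i$ and
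\[
\Sigma:=\{z\in Z\setminus\{O\}:L_z=L\}=(\M\cap V_0)\setminus A .
\]
Then $A_i\setminus A=K\Sigma$.

We first build a tubular neighborhood of $K\Sigma$, in the manner of Luna's slices \cite{Lu}. Decompose $\g=\lf\oplus\z\oplus\q$ orthogonally, where $\z$ is the centralizer of $\lf$. For $z\in V_0$ we have $\z z\subset V_0$ and $\q z\subset V'$. So $\M\cap V_0$ is defined in $V_0$ by the equations $\langle Yz,z\rangle=0$, $Y\in\z\cap\p$. For $z\in\Sigma$, the map $Y\mapsto Yz$ is injective on $\z\cap\p$. It is also injective on $\q$, since $\g_z$ normalizes $\lf$ and hence lies in $\lf\oplus\z$. Therefore $\Sigma$ is a submanifold of $V_0$ with normal space $(\z\cap\p)z$, and
\[
\mathcal S:=\{z+v:\ z\in\Sigma,\ v\in V',\ v\perp\q z\}
\]
is a submanifold invariant under $L$ and $K'$. It satisfies
\[
V=T_z\mathcal S\oplus\q z\oplus(\z\cap\p)z,\qquad\forall z\in\Sigma .
\]
Put $\p':=\p\cap\lf^\perp$. The Lie algebra of $K'$ is $\kk\cap(\lf\oplus\z)$, and $K\times_{K'}\Sigma\to K\Sigma$ is a homeomorphism. It follows that $(k,Y,w)\mapsto ke^Yw$ is a diffeomorphism from a neighborhood of $K\times_{K'}\Sigma$ in $K\times_{K'}(\p'\times\mathcal S)$ onto a neighborhood of $K\Sigma$ in $V$.

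Take $U$ from Lemma \ref{sub}, applied with $A\cap V_0$. For small $w$ put
\[
\mathcal F(g,\omega,w):=\beta(g,g^{-1}\omega)U_{g^{-1}\omega}(w),\qquad
U^*_\omega(ke^Yw):=\mathcal F(ke^Y,\omega,w)\quad(w\in\mathcal S).
\]
By (B1), (B2) and Lemma \ref{sub}(i), $U^*$ is well defined and $K$-equivariant. Every $g$ near $1$ can be written as $ke^Yl$ with $l\in L$ near $1$. Lemma \ref{sub}(ii) then gives
\[
U^*_\omega(gw)=\mathcal F(g,\omega,w)+O(|v|^N),\qquad w=z+v\in\mathcal S,
\]
for every $N$. Since $\mathcal F(g'g,g'\omega,w)=\beta(g',\omega)\mathcal F(g,\omega,w)$, we conclude that
\begin{equation}\label{star}
U^*_{g'\omega}\,g'-\beta(g',\omega)U^*_\omega\ \text{ is flat along }\Omega\times K\Sigma\ \text{ for $g'$ near $1$}.
\end{equation}

It remains to extend the jet of $U^*$ across $A$. For $z\in\Sigma$ put $\delta(z):=\dist(z,A\cap V_0)$. The function $\mathcal F(g,\omega,w)-gw$ is flat along $\{1\}\times\Omega\times(A\cap V_0)$, because $\theta$ and $U-\id$ are flat there. Its derivatives at $(1,\omega,z)$ are thus $O(\delta(z)^N)$ for every $N$.

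Near $z$ write $x=e^Xe^Yw$ with $X\in\q\cap\kk$, $Y\in\p'$ and $w\in\mathcal S$. Each Taylor coefficient of $x\mapsto(X,Y,w)$ at $z$ is a continuous semialgebraic function of $z\in\Sigma$. On a bounded set it is therefore at most a constant times a power of $\delta(z)^{-1}$. By the chain rule and $K$-equivariance, all derivatives of $U^*-\id$ on $\Omega\times K\Sigma$ tend to $0$ at $\Omega\times A$.

Apply Lemma \ref{whit} of the Appendix to the intersections of $A$ and $A_i$ with a small closed ball, and average over $K$. We get a smooth $K$-equivariant map with the Taylor series of $U^*$ along $\Omega\times K\Sigma$ and that of $\id$ along $\Omega\times A$. By (\ref{star}), conjugation by this map makes $\beta$ flat along $A_i$. \qquad$\Box$

\section{Sharpness of the dimension bounds}

The next example adapts the construction of \cite{GS,CG} to uniform lattices. It uses closed orbits whose stabilizers have noncompact center.

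\begin{thm}\label{T4}
Let $\Gamma$ be a uniform lattice in $G=SL(n,\R)$, $n\ge3$, or in $G=Sp(2r,\R)$, $r\ge2$. For every $m\ge\dim G$ there is a smooth local action of $\Gamma$ on $\R^m$ that is not $C^0$ linearizable.
\end{thm}

{\bf Proof}. Let $\mathfrak a^+$ be the open chamber of diagonal matrices in $\g$ with decreasing entries, and let $\mathcal R:=\Ad G\,(\mathfrak a^+)$. For $x\in\mathcal R$ let $a(x)\in\mathfrak a^+$ be its diagonal form, and let $v(x)$ be an eigenvector for its largest eigenvalue. The function
\[
c(g,x):=\log\big(|gv(x)|/|v(x)|\big)
\]
is a cocycle over the adjoint action and is constant on rays.

Take a nonzero smooth $\chi\ge0$ with compact support in the unit sphere of $\mathfrak a^+$. Put $\tau(x):=\chi(a/|a|)e^{-1/|a|}$ on $\mathcal R$, and $\tau:=0$ elsewhere. Where $\tau>0$, the eigenvalue gaps are at least a constant times $|a|$. By Cauchy's formula for spectral projections, the derivatives of $a$ and of $c(g,\cdot)$ are bounded there, on bounded sets, by powers of $|a|^{-1}$. So $\tau$ is smooth, and all its derivatives are $O(|a|^N)$ for every $N$.

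The flow $\varphi^t$ of the field $\tau(x)x$ is complete, preserves rays and commutes with $\Ad G$. Hence
\[
\rho(g)x:=\varphi^{c(g,x)}(\Ad g\,x)\quad(x\in\mathcal R),\qquad\rho(g)x:=\Ad g\,x\quad(x\notin\mathcal R)
\]
defines an action. The same bounds show that it is smooth and that $\rho(g)-\Ad g$ is flat at $O$. We extend it to $\g\times\R^{m-\dim G}$ by the identity on the second factor.

The lattice contains an $\R$-regular element $\gamma$ \cite{Pr}. After conjugating $\Gamma$, we may assume that $\gamma$ is diagonal with entries of strictly decreasing modulus. Let $F$ be the fixed space of the linear part of $\rho(\gamma)$. On $\mathcal R$, the point $\rho(\gamma)x$ is a positive multiple of $\Ad\gamma\,x$. Comparing eigenvalues shows that every fixed point of $\rho(\gamma)$ lies in $F$.

On the other hand, the points $x\in\mathfrak a^+$ with $\tau(x)>0$ lie in $F$ and accumulate at $O$. They are not fixed by $\rho(\gamma)$, since $c(\gamma,x)=\log|\gamma_{11}|>0$. A homeomorphism satisfying (\ref{conj}) would map a neighborhood of $O$ in $F$ injectively into $F$, fixing $O$ and omitting these points. This contradicts invariance of domain. \qquad$\Box$

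\begin{re}{\rm
Let $m(\Gamma)$ be the least dimension in which $\Gamma$ has a smooth local action that is not $C^\infty$ linearizable. Theorems \ref{T3} and \ref{T4} give
\[
\begin{array}{lrcl}
\Gamma\subset SL(n,\R),\ n\ge7:\quad& n(n+1)/2&\le m(\Gamma)\le& n^2-1,\\[2pt]
\Gamma\subset Sp(2r,\R),\ r\ge4:& 2r^2-r-1&\le m(\Gamma)\le& 2r^2+r.
\end{array}
\]
In the symplectic case $m(\Gamma)/\dim G\to1$ as $r\to\infty$, uniformly in $\Gamma$. We do not determine the exact values. At the two lower bounds, stabilizers with simple factors of rank one appear, such as $SO(n-1,1)$ for quadratic forms, and Lemma \ref{coh} does not cover them. Nonuniform lattices are not treated either, since our estimates use the compactness of $\Omega$.}
\end{re}

\section*{Appendix: Whitney extension on semialgebraic sets}

The following is a standard consequence of Whitney's theorem \cite{Wh}.

\begin{lm}\label{whit}
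Let $A\subset A'$ be compact semialgebraic subsets of $V$, with $A'$ connected. Let $u$ be smooth near $\Omega\times(A'\setminus A)$. Suppose that every derivative of $u$, restricted to this set, tends to $0$ at $\Omega\times A$. Then some smooth function on $\Omega\times V$ is flat along $\Omega\times A$ and has the Taylor series of $u$ along $\Omega\times(A'\setminus A)$.
\end{lm}

{\bf Proof}. By a partition of unity we may replace $\Omega$ by a closed cube $I$. Define continuous functions $u_\alpha$ on $I\times A'$ by $u_\alpha:=\partial^\alpha u$ off $I\times A$ and $u_\alpha:=0$ on $I\times A$. Any two points $x,y\in I\times A'$ are joined in this set by an arc of length $\ell\le C|x-y|^c$ \cite[\S6]{BM}. Along the arc, $u_\alpha$ is Lipschitz and $du_\alpha=\sum_iu_{\alpha+e_i}dx_i$ almost everywhere. Repeated integration bounds the remainder of the Taylor expansion of $u_\alpha$ to order $p$ by $C_{\alpha,p}\ell^{p+1}$. Since $p$ is arbitrary, $(u_\alpha)$ is a $C^\infty$ Whitney field, and \cite{Wh} extends it. \qquad$\Box$

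{\footnotesize
\begin{thebibliography}{99}
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, {\it Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.
\bibitem{BM} E. Bierstone and P. Milman, Semianalytic and subanalytic sets, {\it Publ. Math. IH\'ES} {\bf 67} (1988), 5--42.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.
\bibitem{Bo} A. Borel, Compact Clifford--Klein forms of symmetric spaces, {\it Topology} {\bf 2} (1963), 111--122.
\bibitem{CG} G. Cairns and \'E. Ghys, The local linearization problem for smooth $SL(n)$-actions, {\it Enseign. Math.} {\bf 43} (1997), 133--171.
\bibitem{Ch} M. Chaperon, G\'eom\'etrie diff\'erentielle et singularit\'es de syst\`emes dynamiques, {\it Ast\'erisque} {\bf 138--139} (1986).
\bibitem{DR} F. Dumortier and R. Roussarie, Smooth linearization of germs of $\R^2$-actions and holomorphic vector fields, {\it Ann. Inst. Fourier} {\bf 30} (1980), 31--64.
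\bibitem{Fi} D. Fisher, Local rigidity of group actions: past, present, future, arXiv:math/0507455.
\bibitem{FH} D. Fisher and T. Hitchman, Strengthening Kazhdan's property (T) by Bochner methods, {\it Geom. Dedicata} {\bf 160} (2012), 333--364.
\bibitem{FM} D. Fisher and G. Margulis, Local rigidity of affine actions of higher rank groups and lattices, {\it Ann. Math.} {\bf 170} (2009), 67--122.
\bibitem{FMe} D. Fisher and K. Melnick, Smooth and analytic actions of $SL(n,\R)$ and $SL(n,\mathbb Z)$ on closed $n$-dimensional manifolds, {\it Kyoto J. Math.} {\bf 64} (2024), 873--904.
\bibitem{GS} V. Guillemin and S. Sternberg, Remarks on a paper of Hermann, {\it Trans. Amer. Math. Soc.} {\bf 130} (1968), 110--116.
\bibitem{KN} G. Kempf and L. Ness, The length of vectors in representation spaces, Lecture Notes in Math. {\bf 732}, Springer, 1979, 233--243.
\bibitem{Ku} A. G. Kushnirenko, Linear-equivalent action of a semisimple Lie group in the neighborhood of a stationary point, {\it Funct. Anal. Appl.} {\bf 1} (1967), 89--90.
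\bibitem{Lu} D. Luna, Sur certaines op\'erations diff\'erentiables des groupes de Lie, {\it Amer. J. Math.} {\bf 97} (1975), 172--181.
\bibitem{MZ} I. M\u{a}rcu\c{t} and F. Zeiser, The Poisson linearization problem for $\mathfrak{sl}_2(\mathbb C)$. Part I: Poisson cohomology, preprint, 2022.
\bibitem{Ma} G. A. Margulis, {\it Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.
\bibitem{Mo} D. W. Morris, {\it Introduction to Arithmetic Groups}, Deductive Press, 2015.
\bibitem{Oh} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, {\it Duke Math. J.} {\bf 113} (2002), 133--192.
\bibitem{Pr} G. Prasad, $\R$-regular elements in Zariski-dense subgroups, {\it Quart. J. Math.} {\bf 45} (1994), 541--545.
\bibitem{Ri} R. W. Richardson, A rigidity theorem for subalgebras of Lie and associative algebras, {\it Illinois J. Math.} {\bf 11} (1967), 92--110.
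\bibitem{RS} R. W. Richardson and P. J. Slodowy, Minimum vectors for real reductive algebraic groups, {\it J. London Math. Soc.} {\bf 42} (1990), 409--429.
\bibitem{RHW} F. Rodriguez Hertz and Z. Wang, Real-analytic actions of lattices in $SL(n,\R)$ on compact $n$-manifolds, arXiv:2611.27055.
\bibitem{So} M. Son, Real analytic $SL(n,\R)$-actions on closed manifolds, arXiv:2508.04499.
\bibitem{St} S. Sternberg, On the structure of local homeomorphisms of Euclidean $n$-space II, {\it Amer. J. Math.} {\bf 80} (1958), 623--631.
\bibitem{Sto} D. Stowe, Stable orbits of differentiable group actions, {\it Trans. Amer. Math. Soc.} {\bf 277} (1983), 665--684.
\bibitem{Wh} H. Whitney, Analytic extensions of differentiable functions defined in closed sets, {\it Trans. Amer. Math. Soc.} {\bf 36} (1934), 63--89.
\bibitem{ZZ} W. M. Zhang and W. N. Zhang, Sharpness for $C^1$ linearization of planar hyperbolic diffeomorphisms, {\it J. Differential Equations} {\bf 257} (2014), 4470--4502.
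\end{thebibliography}}
\end{document}
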